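\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbf{E}}
\newcommand{\TM}{\mathfrak{M}}
\newcommand{\Win}{\mathsf{Win}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Broadcast Coordination and Multiple Descriptions\\ Are Uncomputable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An encoder observes a finite memoryless source and sends two messages over noiseless links. We ask for the least total rate in two settings: the broadcast coordination network of Cuff, Permuter, and Cover, and the classical two-description problem. In both, no algorithm approximates the answer to within any fixed number of bits. More strongly, for every $K>1$ it is undecidable whether two descriptions need at most $1/K$ or at least $K$ bits of redundancy. Every computable inner or outer bound is therefore off by arbitrarily many bits on some instance. This includes the Zhang--Berger region and each of its finite-letter extensions.

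The same construction shows that it is undecidable whether the asymptotic value of a classical two-player game under parallel repetition is close to one or close to zero. The proofs are reductions from the undecidability of subgroup tests.
\end{abstract}

\begin{IEEEkeywords}
Coordination capacity, multiple descriptions, parallel repetition, single-letter characterization, subgroup tests, task assignment, undecidability.
\end{IEEEkeywords}

\section{Introduction}

Cuff, Permuter, and Cover \cite{cpc} asked which joint distributions of actions a rate-limited network can sustain. They solved several networks and ended by singling out one that resisted them. In this \emph{broadcast network}, one node observes a source and sends a separate message to each of two other nodes, whose actions must be coordinated with the source and with each other. There is one encoder, no noise, and no side information.

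Their inner bound coincides with the scheme of Zhang and Berger \cite{zb} for an older problem on the same two links, the problem of \emph{multiple descriptions} \cite{wwz}, \cite{egc}. There each message must give a useful reconstruction alone, and the two together must give a better one. The rate region is known for the quadratic Gaussian case \cite{ozarow}, when there is no excess sum rate \cite{ahlswede}, and when one decoder must recover a function of the source \cite{fuyeung}. The general region has been open since about 1980. Recently Brolin, Chen, and Liu \cite{bcl} showed that the Zhang--Berger region is not always tight, by a two-letter improvement of about $10^{-6}$ nats. This leaves open whether the region is nearly tight, and whether a better formula exists.

We show that neither problem has a formula that can be evaluated, even approximately. No algorithm can distinguish instances where the two messages need almost no redundancy from instances where they need an arbitrarily large amount. The following observation indicates where the difficulty comes from.

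{\it Paying once for two tasks:} At each time, each receiver is told a random string and must output an ordered pair of strings that contains it. Call the two pairs $A$ and $B$. The first receiver must also choose one of $q$ tasks, avoiding a forbidden task $\Gamma(A,B)$ listed in a large random table. Steering it away from one task costs $\log\frac{q}{q-1}$ bits \cite[Example 1]{cpc}. Now let the receivers match up the times two by two, and output at both times of a match the same pair, made of the two strings they were told. The forbidden task is then the same at both times, and the price is paid only once.

With several tables, a good code needs several matchings of the time axis, and restrictions on the actions impose relations among them. Choosing a code then amounts to choosing permutations with prescribed local behavior. Bowen, Chapman, Lubotzky, and Vidick \cite{bclv} and Bowen, Chapman, and Vidick \cite{bcv}, building on \cite{mipre}, proved that this problem is undecidable even when a small fraction of errors is allowed. We use their theorem as a black box. Our work is to show that no other kind of code can substitute for the permutations, and to magnify the penalty when the permutations do not exist.

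Several ingredients have precedents. Making many rounds of a game succeed or fail together, by copying the questions of other rounds into the answers, is the idea of Feige and Verbitsky \cite{fv}. Li \cite{li}, K\"uhne and Yashfe \cite{ky}, and Yashfe \cite{yashfe} encoded group relations in entropy constraints to prove undecidability for network coding and for entropic and almost entropic vectors. Those results concern exact feasibility, with a network or a number of variables that grows with the instance. Our rigidity lemma combines Marton's coupling inequality \cite{marton} with H\aa stad's dictatorship test \cite{hastad}, and is similar in spirit to Farah's stability results for approximate homomorphisms \cite{farah}. The hashing and random table arguments adapt standard tools from randomness extraction \cite{cg}, \cite{ill}.

Section \ref{sec:setting} defines the problems, and Section \ref{sec:results} states the results. The proofs of the theorems are collected in Section \ref{sec:proofs}.

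\section{Coordination, Descriptions, and Games}
\label{sec:setting}

\subsection{Problem specifics}

Alphabets are finite, logarithms are to base two, and $[n]=\{1,\dots,n\}$. A function of letters is applied to a sequence letter by letter. In both coding problems the source $X^n$ is i.i.d.\ according to $p_0$, and the encoder computes from it two messages $M_1\in[2^{nR_1}]$ and $M_2\in[2^{nR_2}]$.

\begin{definition}[Broadcast coordination \cite{cpc}]
Node Y computes $Y^n$ from $M_1$, and node Z computes $Z^n$ from $M_2$. The triple $(R_1,R_2,p(y,z|x))$ is achievable if, for some sequence of codes, the joint type of $(X^n,Y^n,Z^n)$ converges in probability to $p_0(x)p(y,z|x)$. The coordination capacity region $\mathcal C_{p_0}$ is the closure of the set of achievable triples. The \emph{redundancy} of the instance $(p_0,p)$ is
\[
\min\{R_1+R_2:(R_1,R_2,p)\in\mathcal C_{p_0}\}-I(X;Y,Z).
\]
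\end{definition}

For multiple descriptions we need only a special case, in which the central decoder is lossless and the side distortions take the values zero and one.

\begin{definition}[Two descriptions]
An instance consists of $p_0$ and two distortion measures $d_j:\mathcal X\times\hat{\mathcal X}_j\to\{0,1\}$, $j=1,2$, each with a zero in every row. Decoder $j$ computes $\hat X_j^n$ from $M_j$. A central decoder estimates $X^n$ from $(M_1,M_2)$ under Hamming distortion. The pair $(R_1,R_2)$ is achievable if all three expected average distortions can be made to tend to zero. The \emph{redundancy} of the instance is the infimum of $R_1+R_2-H(X)$ over achievable pairs.
\end{definition}

Each redundancy is the excess over a cut-set bound, so it is nonnegative. Both problems will be built from a game.

\begin{definition}[Game]
A game $G$ consists of action sets $\mathcal Y$ and $\mathcal Z$, maps $s:\mathcal Y\to\mathcal S$ and $t:\mathcal Z\to\mathcal T$, and a set $\Win\subset\mathcal Y\times\mathcal Z$. Each of $\mathcal S$ and $\mathcal T$ is the set of all binary strings of some length. In the $n$-fold game, the questions $S^n$ and $T^n$ are independent and uniform. One player computes $Y^n$ from $S^n$, and the other computes $Z^n$ from $T^n$. They win at time $i$ if $s(Y_i)=S_i$, $t(Z_i)=T_i$, and $(Y_i,Z_i)\in\Win$. Let $\omega(G^n)$ be the largest probability of winning at all $n$ times. The \emph{asymptotic value} is
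\[
\bar\omega(G)=\lim_n\omega(G^n)^{1/n}=\sup_n\omega(G^n)^{1/n}.
\]
\end{definition}

\subsection{Preliminary observations}

If a random variable $R$ consists of $N$ bits, its \emph{deficiency} is $\Delta(R)=N-H(R)$. Discarding bits cannot increase the deficiency. For a random variable $A$, a value $a$ is \emph{$\kappa$-light} if $\Pr(A=a)\le2^{-\kappa}$.

\begin{lemma}[Three entropy bounds]
For any $W,A,B,U$,
\begin{equation}\label{eq:common}
H(W|U)\le H(W|A,U)+H(W|B,U)+I(A;B|U).
\end{equation}
If $R$ is an array of $\ell$-bit strings and $\mathcal I$ is a set of positions determined by $U$, then
\begin{equation}\label{eq:subset}
H(R_{\mathcal I}|R_{\mathcal I^c},U)\ge\ell\,\E|\mathcal I|-\Delta(R)-H(U).
\end{equation}
If $B$ consists of $\ell$ bits, then for any $A$,
\begin{equation}\label{eq:light}
H(B)\le1+\kappa+H(B|A)+\ell\Pr(A\text{ is $\kappa$-light}).
\end{equation}
\end{lemma}

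\begin{proof}
For (\ref{eq:common}), use $I(W;A|U)\le I(B;A|U)+H(W|B,U)$. For (\ref{eq:subset}), use $H(R|U)\ge H(R)-H(U)$ and $H(R_{\mathcal I^c}|U)\le\ell\,\E|\mathcal I^c|$. For (\ref{eq:light}), condition on whether $A$ is light, and note that fewer than $2^\kappa$ values are not light.
\end{proof}

\section{Uncomputability---Main Results}
\label{sec:results}

Throughout, $\TM$ is a Turing machine run on the empty input, and $K$ is a positive integer.

\subsection{Broadcast}

\begin{theorem}[Coordination capacity is uncomputable]\label{thm:bc}
There is an algorithm that, given $\TM$ and $K$, outputs a uniform source $p_0$ and a finite nonempty list of rational distributions $p(y,z|x)$ such that:
\begin{enumerate}
\item if $\TM$ halts, some distribution in the list has redundancy at most $1/K$;
\item otherwise, every distribution in the list has redundancy at least $K$.
\end{enumerate}
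\end{theorem}

{\em Discussion:} Suppose an algorithm could approximate the minimum sum rate for a given rational $(p_0,p)$ to within some constant. Taking $K$ large and running it on every member of the list would decide whether $\TM$ halts. So no such algorithm exists, whatever the constant. By contrast, if the same two links are arranged in a cascade, the region is given by two mutual informations \cite[Theorem 5]{cpc}.

\subsection{Multiple descriptions}

\begin{theorem}[The two-description region is uncomputable]\label{thm:md}
There is an algorithm that, given $\TM$ and $K$, outputs a two-description instance with a uniform source such that:
\begin{enumerate}
\item if $\TM$ halts, the redundancy is at most $1/K$, and this is achieved by a fixed-length code that never errs;
\item otherwise, the redundancy is at least $K$.
\end{enumerate}
\end{theorem}

{\em Discussion:} A side distortion relates one reconstruction to the source and says nothing about the other reconstruction. Thus Theorem \ref{thm:md} is not a special case of Theorem \ref{thm:bc}. We make the decoders coordinate by arranging that incompatible reconstructions both contain the same long piece of the source, which must then be sent twice.

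Call a real function of rational instances \emph{computable} if an algorithm evaluates it to any requested accuracy.

\begin{corollary}[Every computable bound fails]\label{cor:bounds}
In either problem, let $U$ be a computable function of the instance, and fix $K$.
\begin{enumerate}
\item If $U$ is an upper bound on the redundancy, then some instance has redundancy at most $1/K$ and $U\ge K$.
\item If $U$ is a lower bound on the redundancy, then some instance has redundancy at least $K$ and $U\le1/K$.
\end{enumerate}
\end{corollary}

For example, the Zhang--Berger bound on the redundancy is the minimum of $I(X;W)+I(\hat X_1;\hat X_2|W)$ over distributions with zero distortion and $|\mathcal W|\le|\mathcal X|+5$ (see \cite{bcl}). This is computable. So is its $k$-letter extension, even if $k$ is an arbitrary computable function of the instance. The corollary applies in the same way to any single-letter expression that can be evaluated by means of cardinality bounds. It does not exclude formulas with unbounded auxiliary variables, such as those of \cite{lifo}.

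\subsection{Repeated games}

\begin{theorem}[The asymptotic value is uncomputable]\label{thm:rep}
There is an algorithm that, given $\TM$ and $K$, outputs a game $G$ with $\bar\omega(G)\ge2^{-1/K}$ if $\TM$ halts, and $\bar\omega(G)\le2^{-K}$ otherwise.
\end{theorem}

{\em Discussion:} The players are classical and their questions are independent. The asymptotic value was studied by Feige and Lov\'asz \cite{fl}, and Raz \cite{raz} proved that it is less than one whenever $\omega(G)<1$. For projection games, the bound of Dinur and Steurer \cite{ds} does distinguish asymptotic values near zero from those near one. Theorem \ref{thm:rep} shows that nothing comparable is possible for general games.

\section{Proofs}
\label{sec:proofs}

We start from an undecidable question about permutations (Section \ref{sub:tests}) and show that entropy constraints can force a permutation to exist (Section \ref{sub:rigid}). This gives an undecidable entropy problem with a small gap, which we amplify (Section \ref{sub:systems}) and convert into a game (Section \ref{sub:game}). All three theorems follow from that game.

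\subsection{Subgroup tests}
\label{sub:tests}

Let $\mathcal G$ be a finite nonempty set, and let $\mathcal W$ be the set of elements of length at most $\rho$ in the free group on $\mathcal G$, where $\rho\ge1$. A choice of permutations $\sigma(a)$ of $[n]$, one for each $a\in\mathcal G$, extends to an action of the free group. Given a family $\mathcal H$ of subsets of $\mathcal W$, call a point $i\in[n]$ \emph{good} if
\[
\{w\in\mathcal W:\sigma(w)i=i\}\in\mathcal H.
\]

\begin{theorem}[Subgroup tests are undecidable \cite{bclv}, \cite{bcv}]\label{thm:tests}
There is an algorithm that, given $\TM$, outputs $\mathcal G$, $\rho$, $\mathcal H$, and a rational $\gamma\in(0,1)$ with the following properties. If $\TM$ halts, then for some $n$ there is an action on $[n]$ in which every point is good. Otherwise, in every action on every $[n]$, at least $\gamma n$ points are not good.
\end{theorem}

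This is the consequence of Theorems 7.3 and 7.4 drawn in \cite[Section 7]{bclv}, where Theorem 7.4 is the main result of \cite{bcv}. In their terminology, the test has a perfect finitely described strategy in the first case. In the second it has sofic value at most $1-2^{-c|\TM|^c}$, for a universal constant $c$. Take $\mathcal H$ to consist of the sets that pass every challenge of positive probability.

We add to $\mathcal H$ the set $\{1,a\}$ for one generator $a$. This creates no good points, because a point fixed by $a$ is also fixed by $a^{-1}$. It ensures that some member of $\mathcal H$ contains the identity.

\subsection{Permutations from entropy}
\label{sub:rigid}

Regard sequences as functions on $[n]$, and let $\dist$ be the fraction of positions at which two sequences differ. In this subsection $Q$ and $Q'$ are random sequences of $n$ strings of $\ell$ bits each, and
\begin{equation}\label{eq:standing}
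\Delta(Q)\le Cn,\qquad\Delta(Q')\le Cn,\qquad\ell\ge48(C+3)/\eta
\end{equation}
for some $C\ge0$ and $0<\eta<1$. A \emph{mask} is a random element of $\{0,1\}^n$, which may depend on $(Q,Q')$ in any way. Write $Q_{d=c}$ for the restriction of $Q$ to $\{i:d(i)=c\}$. A pair of masks $(d,d')$ is \emph{matched} if
\[
H(Q_{d=c}\,|\,Q'_{d'=c},d,d')\le Cn\qquad\text{for }c=0,1.
\]
If $Q'=Q\circ\pi$ for a fixed permutation $\pi$, then $(d,d\circ\pi)$ is matched. We prove an approximate converse.

\begin{lemma}[Matched masks have the same type]\label{lem:venn}
For any three matched pairs $(d_j,d'_j)$, jointly distributed in any way, and any $\phi:\{0,1\}^3\to[0,1]$,
\[
\Bigl|\E\frac1n\sum_i\phi\bigl(d_1(i),d_2(i),d_3(i)\bigr)-\E\frac1n\sum_i\phi\bigl(d'_1(i),d'_2(i),d'_3(i)\bigr)\Bigr|\le\eta.
\]
\end{lemma}

\begin{proof}
Let $U$ consist of the six masks, so $H(U)\le6n$. If $A$ and $B$ are sets of positions determined by $U$, then (\ref{eq:subset}) gives
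\[
I(Q'_A;Q'_B|Q'_{A\cap B},U)=H(Q'_{A\setminus B}|Q'_{A\cap B},U)-H(Q'_{A\setminus B}|Q'_B,U)\le(C+6)n.
\]
Fix $(c_1,c_2,c_3)\in\{0,1\}^3$. Put $A_j=\{d_j=c_j\}$ and $A'_j=\{d'_j=c_j\}$, and let $A_*=\bigcap_jA_j$ and $A'_*=\bigcap_jA'_j$. Since the pairs are matched, $H(Q_{A_*}|Q'_{A'_j},U)\le Cn$ for each $j$. Two applications of (\ref{eq:common}) give
\[
H(Q_{A_*}|Q'_{A'_*},U)\le3Cn+2(C+6)n.
\]
Together with (\ref{eq:subset}), this yields
\[
\ell\,\E|A_*|-(C+6)n\le H(Q_{A_*}|U)\le\ell\,\E|A'_*|+(5C+12)n.
\]
Hence $\E|A_*|-\E|A'_*|\le6(C+3)n/\ell\le\eta n/8$ for each of the eight patterns. The two expected joint types are therefore within $\eta$ in total variation.
\end{proof}

\begin{lemma}[Rigidity]\label{lem:rigid}
Assume (\ref{eq:standing}), and suppose that some matched pair $(e,e')$ satisfies $H(e|Q,Q')\ge(1-\eta^2)n$. Then there is a random permutation $\pi$ of $[n]$, generated from $(Q,Q')$ and new independent randomness, such that every matched pair $(d,d')$ satisfies
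\[
\E\dist(d',d\circ\pi)\le300\eta.
\]
\end{lemma}

\begin{proof}
Marton's inequality \cite{marton} implies that any distribution $\mu$ on $\{0,1\}^n$ can be coupled with the uniform distribution at expected distance at most $\sqrt{1-H(\mu)/n}$. Apply it to the conditional distribution of $e$ given each value of $\Omega=(Q,Q')$. By concavity, we obtain a joint distribution of $(\Omega,e,e',\tilde e)$ in which $\tilde e$ is uniform and independent of $\Omega$, and $\E\dist(e,\tilde e)\le\eta$.

For each $v\in\{0,1\}^n$, use new randomness to draw $(G(v),G'(v))$ from the conditional distribution of $(e,e')$ given $\Omega$ and $\tilde e=v$. Call a mask $x$ \emph{generic} if it is uniform and independent of $(\Omega,G,G')$. For generic $x$, the tuple $(\Omega,G(x),G'(x),x)$ is distributed as $(\Omega,e,e',\tilde e)$. So the pair $(G(x),G'(x))$ is matched, and $\E\dist(G(x),x)\le\eta$. Lemma \ref{lem:venn} now gives the following rule.
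\begin{quote}
$(*)$ If $x_1,x_2,x_3$ are each generic, then replacing every $x_j$ by $G'(x_j)$ changes the expected average of any $\phi:\{0,1\}^3\to[0,1]$ by at most $4\eta$.
\end{quote}
Let $g_i(v)=(-1)^{G'(v)(i)}$, and let $\hat g_i(A)$, $A\subset[n]$, be its Fourier coefficients. Below, $x$ and $\tilde x$ are independent uniform masks, independent of everything else, and $\bar\E$ denotes expectation together with the average over $i$.

{\em Balance.} Apply $(*)$ to $x$ and its complement $\bar x$, which agree nowhere. Then $G'(x)$ and $G'(\bar x)$ agree in an expected fraction at most $4\eta$ of the positions. Since $\hat g_i(\emptyset)$ is the mean of $(g_i(x)+g_i(\bar x))/2$ over $x$, we get $\bar\E|\hat g_i(\emptyset)|\le4\eta$.

{\em Each output copies one input.} Apply $(*)$, with $\phi$ the parity, to $x$, $\tilde x$, and $x\oplus\tilde x\oplus\nu$, where $\nu$ is independent Bernoulli$(1/4)$ noise. Expanding in characters gives
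\[
\bar\E\sum_A2^{-|A|}\hat g_i(A)^3\ge\tfrac12-8\eta.
\]
Let $m_i=\max_k\hat g_i(\{k\})$, attained at $k=\pi_0(i)$. By Parseval's identity, the terms with $A\ne\emptyset$ sum to at most $\frac12\max(m_i,\frac12)$. Thus $\bar\E\max(m_i,\frac12)\ge1-24\eta$. On $[-1,1]$ we have $1-m\le4(1-\max(m,\frac12))$. So every generic mask $x'$ satisfies
\begin{equation}\label{eq:dictator}
\E\dist(G'(x'),x'\circ\pi_0)=\bar\E\,\frac{1-m_i}{2}\le48\eta.
\end{equation}

{\em The map $\pi_0$ is nearly a bijection.} Let $\chi$ be the indicator of the image of $\pi_0$. Both $x$ and $x\oplus\chi$ are generic, and their compositions with $\pi_0$ differ everywhere. By (\ref{eq:dictator}), $\E\dist(G'(x),G'(x\oplus\chi))\ge1-96\eta$. By $(*)$, the image of $\pi_0$ has expected size at least $(1-100\eta)n$. Keep one preimage of each point of the image and reassign the other points, to obtain a permutation $\pi$. Then (\ref{eq:dictator}) holds for $\pi$ with $148\eta$ in place of $48\eta$.

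{\em Arbitrary masks.} Let $(d,d')$ be matched. Both $x$ and $x\oplus d$ are generic, so $\E\dist(d,G(x)\oplus G(x\oplus d))\le2\eta$. By Lemma \ref{lem:venn} with $\phi$ the parity, $\E\dist(d',G'(x)\oplus G'(x\oplus d))\le3\eta$. Finally, $G'(x)\oplus G'(x\oplus d)$ is within expected distance $296\eta$ of $(x\circ\pi)\oplus((x\oplus d)\circ\pi)=d\circ\pi$.
\end{proof}

\subsection{Repetition systems}
\label{sub:systems}

We next isolate what node Z will be asked to do. It receives an input at each time, fills in some slots, and tries to make the values in the slots repeat.

\begin{definition}[System and plan]
A \emph{system} consists of a finite set $\mathcal Z$, a surjective input map $t:\mathcal Z\to\{0,1\}^L$, and maps $f_{j,u}:\mathcal Z\to\{0,1\}^\lambda$ for $j\in[J]$ and $u\in[k]$. For a random sequence $Z^n$, write $T^n=t(Z^n)$. The $j$th \emph{family} is the array $F_j=(f_{j,u}(Z_i))$, indexed by the \emph{slots} $(i,u)\in[n]\times[k]$. Put
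\[
\Phi(Z^n)=\frac1{J\lambda}\sum_{j=1}^JH(F_j).
\]
The system is \emph{$(b,\theta)$-sound} if, for every $n$ and every distribution of $Z^n$,
\[
\Phi(Z^n)\ge b\,\frac{H(T^n)}L-\theta n.
\]
A \emph{plan} of length $n$ consists of, for each $j$, a partition of the slots into $n$ classes of size $k$, together with a rule that assigns to every input sequence $\tau^n$ a sequence $z^n$ with $t(z^n)=\tau^n$. The partitions do not depend on $\tau^n$, and each family of $z^n$ must be constant on each class of its partition.
\end{definition}

A plan gives $\Phi\le n$ for every input distribution. Plans can be concatenated, so their lengths can be replaced by any multiples.

The \emph{$m$th power} of a system has alphabet $\mathcal Z^m$, with all maps applied componentwise. It multiplies $L$ and $\lambda$ by $m$ and leaves $J$ and $k$ unchanged. It preserves plans. It also preserves $(b,\theta)$-soundness and inequality (\ref{eq:base}) below: apply the original inequality at length $nm$ and divide by $m$.

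\subsubsection{A small gap}

\begin{lemma}[Base system]\label{lem:base}
From $\TM$ one can compute a system with $k=2$ and rationals $0<\delta\le1$ and $C_0>0$ with the following properties. If $\TM$ halts, the system has a plan. Otherwise, for every $n$ and every distribution of $Z^n$,
\begin{equation}\label{eq:base}
\Phi(Z^n)\ge(1+\delta)n-C_0\frac{\Delta(T^n)}L.
\end{equation}
\end{lemma}

\begin{proof}
{\em Construction.} Take the output of Theorem \ref{thm:tests}, and set
\[
r=\lceil16|\mathcal W|/\gamma\rceil,\qquad\eta=\gamma/(2400\,r\rho|\mathcal W|).
\]
Let $J_1$ be the number of tuples $(a,w,v,c)$ with $a\in\mathcal G$, both $w$ and $wa$ in $\mathcal W$, $v\in[2r]$, and $c\in\{0,1\}$. Set
\[
C=4J_1+4,\qquad\ell=\lceil48(C+3)/\eta\rceil,\qquad N=2J_1+\lceil(4J_1+1)/\eta^2\rceil.
\]
A letter of $\mathcal Z$ consists of $\ell$-bit strings $P$, $Q$, and $(P_a,Q_a)_{a\in\mathcal G}$, together with $2r$-bit labels $(\Lambda_w)_{w\in\mathcal W}$ that satisfy
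\begin{equation}\label{eq:legal}
\{w\in\mathcal W:\Lambda_w=\Lambda_1\}\in\mathcal H.
\end{equation}
Its input is $(P,Q,\xi)$, where $\xi$ is the first half of $\Lambda_1$. The input map is onto because some member of $\mathcal H$ contains the identity.

For each $a$, include $N$ copies of each of the families $(P,P_a)$ and $(Q_a,Q)$. For each tuple $(a,w,v,c)$, let $d$ and $d'$ be the $v$th bits of $\Lambda_w$ and $\Lambda_{wa}$, and include the \emph{masked family}
\begin{equation}\label{eq:masked}
\bigl(P\oplus\mathbf 1(d'=c)\,Q_a,\ \ P_a\oplus\mathbf 1(d=c)\,Q\bigr).
\end{equation}
Thus $\lambda=\ell$ and $J=2N|\mathcal G|+J_1$. From now on the same symbols denote the sequences of these components.

{\em If $\TM$ halts.} Let $\sigma$ be an action on $[n]$ with only good points. Join $i$ to each point $\sigma(w)i\ne i$, for $w\in\mathcal W$. This graph has degree less than $|\mathcal W|$, so it has a proper coloring by $r$-bit strings. Let $\Lambda(i)$ be $\xi(i)$ followed by the color of $i$, and put
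\[
\Lambda_w=\Lambda\circ\sigma(w),\qquad Q_a=Q\circ\sigma(a),\qquad P_a=P\circ\sigma(a)^{-1}.
\]
Then $\Lambda_w(i)=\Lambda_1(i)$ exactly when $\sigma(w)i=i$, so (\ref{eq:legal}) holds. In every family associated with $a$, slot $(i,1)$ has the same value as slot $(\sigma(a)i,2)$. This is a plan.

{\em If $\TM$ does not halt.} Fix a distribution of $Z^n$. Write $\Delta=\Delta(T^n)$ and
\[
\alpha=\sum_a\bigl[H(P_a|P)+H(Q_a|Q)\bigr].
\]
The unmasked families have total entropy at least $2N|\mathcal G|(\ell n-\Delta)+N\alpha$.

For a masked family $j$, put $\beta_j=H(Q_{d=c}|(Q_a)_{d'=c},d,d')$. Since $I(P;Q)\le\Delta$,
\[
I(P,P_a;Q,Q_a,d,d')\le\mu,\qquad\text{where }\mu=\Delta+\alpha+2n.
\]
The first sequence in (\ref{eq:masked}) has entropy at least $H(P|Q,Q_a,d,d')\ge\ell n-\Delta-\mu$. Given the first, the second has entropy at least
\[
H(Q_{d=c}|P,P_a,(Q_a)_{d'=c},d,d')\ge\beta_j-\mu.
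\]
Adding over all families,
\begin{equation}\label{eq:sum}
\sum_jH(F_j)\ge J\ell n-3J\Delta+(N-2J_1)\alpha+\sum_j\beta_j-4J_1n.
\end{equation}
We claim that $\sum_jH(F_j)\ge(J\ell+1)n-(3J+N)\Delta$. This is (\ref{eq:base}) with $\delta=1/(J\ell)$ and $C_0=(3J+N)L/(J\ell)$.

Suppose the claim fails. Then (\ref{eq:sum}) and the choice of $N$ give
\[
\alpha+\Delta\le\eta^2n,\qquad\sum_j\beta_j\le(4J_1+1)n.
\]
We check the hypotheses of Lemma \ref{lem:rigid} for $(Q,Q_a)$. Every pair $(d,d')$ in a masked family for $a$ is matched. Using both values of $c$ for one such pair gives $H(Q|Q_a)\le2n+(4J_1+1)n$. Since $\Delta(Q)\le n$, it follows that $\Delta(Q_a)\le Cn$. Also,
\begin{equation}\label{eq:xi}
H\bigl(\xi\,|\,Q,(Q_a)_{a\in\mathcal G}\bigr)\ge rn-\Delta-\alpha\ge(r-\eta^2)n.
\end{equation}
So the first bits of $\Lambda_1$ and $\Lambda_a$ can serve as $(e,e')$.

Let $\sigma(a)$ be the random permutation supplied by Lemma \ref{lem:rigid}. Adding over the $2r$ bits of the labels,
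\[
\E\dist(\Lambda_{wa},\Lambda_w\circ\sigma(a))\le600r\eta\qquad\text{whenever }w,wa\in\mathcal W.
\]
Composition with a permutation preserves distance, so the same bound holds with $a^{-1}$ in place of $a$. Induction on the length of $w$ gives
\begin{equation}\label{eq:labels}
\E\dist(\Lambda_w,\Lambda_1\circ\sigma(w))\le600r\rho\eta=\frac{\gamma}{4|\mathcal W|}.
\end{equation}

It remains to rule out accidental equalities of labels. Let $D_w$ be the set of points $i$ with $\sigma(w)i\ne i$ and $\xi(\sigma(w)i)=\xi(i)$. The graph on $[n]$ with edges $\{i,\sigma(w)i\}$, $i\in D_w$, has at most $n-|D_w|/2$ components, and $\xi$ is constant on each. Describing $D_w$ takes $n$ bits, so
\[
H(\xi|\sigma)\le n+r\bigl(n-\E|D_w|/2\bigr).
\]
On the other hand, $\sigma$ is generated from $(Q,(Q_a)_a)$ and independent randomness, so (\ref{eq:xi}) gives $H(\xi|\sigma)\ge(r-1)n$. Hence $\E|D_w|\le4n/r\le\gamma n/(4|\mathcal W|)$.

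If $i$ lies in no $D_w$, and $\Lambda_w(i)=\Lambda_1(\sigma(w)i)$ for every $w$, then $i$ is good by (\ref{eq:legal}). By (\ref{eq:labels}) and the last bound, the expected number of other points is at most $\gamma n/2$. This contradicts Theorem \ref{thm:tests}.
\end{proof}

\subsubsection{Amplifying the gap}

We would like to feed the slots of one system into another, so that the factors $1+\delta$ multiply. But (\ref{eq:base}) is useful only for nearly uniform inputs, and the slot values may be far from uniform. Hashing removes this restriction.

\begin{lemma}[Arbitrary inputs]\label{lem:hash}
From $\TM$ and a rational $\theta>0$ one can compute a system with $k=2$ that has a plan if $\TM$ halts and is $(1+\delta,\theta)$-sound otherwise. Here $\delta$ is as in Lemma \ref{lem:base} and does not depend on $\theta$.
\end{lemma}

\begin{proof}
Take a power of the base system whose input length satisfies $L_0\ge4C_0/\theta$, and choose $L\ge4(L_0+1)/\theta$. A letter of the new system consists of an input $\tau\in\{0,1\}^L$ and, for every function $h:\{0,1\}^L\to\{0,1\}^{L_0}$, an old letter $z_h$ with input $h(\tau)$. The new families are the old families of all the $z_h$. Thus the new $\Phi$ is the average over $h$ of the old $\Phi(Z_h^n)$. An old plan, applied for each $h$, gives a new plan.

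For soundness, let $\mathcal I$ be the set of times $i$ at which $T_i$ is $L_0$-light under its conditional distribution given $T^{i-1}$. By (\ref{eq:light}) and the chain rule,
\begin{equation}\label{eq:manylight}
\E|\mathcal I|\ge\frac{H(T^n)-(L_0+1)n}L.
\end{equation}
Let $\tilde T_i=h(T_i)$ if $i\in\mathcal I$, and let $\tilde T_i$ be an erasure symbol otherwise. Fix a value of $T^{i-1}$ and a light value $\tau$. Averaged over $h$, the conditional probability that $\tilde T_i=h(\tau)$ is at most $2^{-L_0}+2^{-L_0}$. By Jensen's inequality, the average over $h$ of $H(\tilde T_i|T^{i-1})$ is at least $(L_0-1)\Pr(i\in\mathcal I)$.

Now $\tilde T^{i-1}$ is a function of $T^{i-1}$, and $H(\mathcal I)\le n$. Therefore, on average over $h$,
\[
H\bigl((h(T_i))_{i\in\mathcal I}\,\big|\,\mathcal I\bigr)\ge H(\tilde T^n)-n\ge L_0\,\E|\mathcal I|-2n.
\]
Conditioning on $\mathcal I$ and discarding the times outside $\mathcal I$ can only decrease the entropy of a family. Apply (\ref{eq:base}) to what remains, for each $h$ and each value of $\mathcal I$, and average:
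\[
\Phi(Z^n)\ge(1+\delta)\E|\mathcal I|-2C_0n/L_0.
\]
With (\ref{eq:manylight}) and the choices of $L_0$ and $L$, this proves the lemma.
\end{proof}

\begin{lemma}[Large gap]\label{lem:large}
From $\TM$ and a positive integer $b$ one can compute a system that has a plan if $\TM$ halts and is $(b,1)$-sound otherwise.
\end{lemma}

\begin{proof}
We first describe how to compose two systems $\Sigma$ and $\Sigma'$. After taking powers, we may assume that the slot length $\lambda$ of $\Sigma$ equals the input length of $\Sigma'$. A composite letter consists of a letter $z$ of $\Sigma$ and, for every $(j,u)$, a letter $z'_{j,u}$ of $\Sigma'$ with input $f_{j,u}(z)$. Its input is $t(z)$. Family $(j,j')$ has the $kk'$ maps $f'_{j',u'}(z'_{j,u})$.

Suppose both systems have plans, which we may take to have the same length $n$. Run the plan of $\Sigma$. For each $j$, give the $n$ class values of family $j$ to the plan of $\Sigma'$, and use each resulting letter at all $k$ slots of its class. The map $(i,u,u')\mapsto(\text{class of }(i,u),u')$ is $k$-to-one, so it pulls each partition of the second plan back to $n$ classes of size $kk'$. This is a plan for the composite.

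Suppose instead that $\Sigma$ is $(b_1,\theta_1)$-sound and $\Sigma'$ is $(b_2,\theta_2)$-sound. For fixed $j$, the $nk$ letters of $\Sigma'$ attached to family $j$ form a sequence with input $F_j$. So the composite satisfies
\[
\Phi\ge\frac1J\sum_j\Bigl(b_2\frac{H(F_j)}\lambda-\theta_2kn\Bigr)\ge b_1b_2\frac{H(T^n)}L-(b_2\theta_1+k\theta_2)n.
\]

Choose $p\ge1$ with $(1+\delta)^p\ge b$, and let $\Sigma_1$ be the system of Lemma \ref{lem:hash} with $\theta=1/(p2^p)$. Let $\Sigma_{i+1}$ be the composite of $\Sigma=\Sigma_1$ and $\Sigma'=\Sigma_i$. If $\TM$ halts, every $\Sigma_i$ has a plan. If not, induction shows that $\Sigma_i$ is $((1+\delta)^i,\,i2^{i-1}\theta)$-sound. Take $\Sigma_p$.
\end{proof}

\subsection{The generic game}
\label{sub:game}

We now charge for slot values by means of task assignment. The next lemma says that avoiding a forbidden task costs mutual information whenever both arguments of the table are unpredictable.

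\begin{lemma}[Task table]\label{lem:table}
Let $q\ge2$ and $\kappa$ be integers with $2^\kappa>8q\ln(q|\mathcal A||\mathcal B|)$. One can compute a table $\Gamma:\mathcal A\times\mathcal B\to[q]$ such that every random triple $(A,V,B)$ in $\mathcal A\times[q]\times\mathcal B$ satisfies
\[
I(A,V;B)\ge\frac{x+y-1-2^{-\kappa}}{4q}-\Pr(V=\Gamma(A,B)),
\]
where $x$ and $y$ are the probabilities that $A$ and $B$, respectively, are $2\kappa$-light.
\end{lemma}

\begin{proof}
Consider sets $\mathcal A'\subset\mathcal A$ and $\mathcal B'\subset\mathcal B$ of size $2^\kappa$ and a function $v:\mathcal A'\to[q]$. We require, for every such choice, that $\Gamma(a,b)=v(a)$ on at least a fraction $1/(2q)$ of $\mathcal A'\times\mathcal B'$. By the Chernoff bound, a random table fails a given requirement with probability at most $\exp(-4^\kappa/(8q))$. There are at most $(q|\mathcal A||\mathcal B|)^{2^\kappa}$ requirements. So a suitable table exists and can be found by search.

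The inequality is trivial unless $x,y\ge2^{-\kappa}$. In that case, the distributions of $A$ and of $B$ conditioned on being light have all atoms at most $2^{-\kappa}$. They are therefore mixtures of uniform distributions on sets of size $2^\kappa$. The channel from $A$ to $V$ is a mixture of functions. Hence, under the product distribution $P_{A,V}\times P_B$, the event $\mathcal E=\{V=\Gamma(A,B)\}$ has probability $p\ge xy/(2q)\ge(x+y-1)/(2q)$. The variational inequality $D(\mu\|\nu)\ge\E_\mu g-\log\E_\nu2^g$, with $g=-\mathbf 1_{\mathcal E}$, gives
\[
I(A,V;B)\ge-\Pr(\mathcal E)-\log(1-p/2)\ge p/2-\Pr(\mathcal E).\qedhere
\]
\end{proof}

\begin{theorem}[Generic game]\label{thm:game}
From $\TM$ and $K$ one can compute a rational $\epsilon>0$ and a game, in which every pair of questions has a winning pair of actions, with the following properties.
\begin{enumerate}
\item If $\TM$ halts, then for some multiple $n$ of $K$ there are maps
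\[
y^n:\mathcal S^n\times\{0,1\}^{n/K}\to\mathcal Y^n,\qquad z^n:\mathcal T^n\to\mathcal Z^n
\]
such that, for every pair of question sequences, some \emph{advice string} in $\{0,1\}^{n/K}$ makes the players win at all $n$ times.
\item Otherwise, for every $n$, all random sequences with $\frac1n\sum_i\Pr((Y_i,Z_i)\notin\Win)\le\epsilon$ satisfy
\begin{equation}\label{eq:game}
I(Y^n;Z^n)+\Delta(s(Y^n))+\Delta(t(Z^n))>Kn.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
{\em Construction.} Take the system of Lemma \ref{lem:large} with $b=12K(K+2)+2$. Put $q=2JK+1$ and $\epsilon=1/(Jk)$. Replace the system by its $m$th power, where $m$ is a large integer chosen below. Then $L$ and $\lambda$ are proportional to $m$, while $J$, $k$, and $q$ stay fixed. The second player's action set and map $t$ are those of the system.

The first player's question contains a string $S_{j,u}$ of $m^j$ bits for each $(j,u)\in[J]\times[k]$. Its action contains, for each $(j,u)$, a list $A_{j,u}$ of $k$ strings of $m^j$ bits, a pointer in $[k]$, and a task $V_{j,u}\in[q]$. The map $s$ returns the strings selected by the pointers.

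Let $\kappa=\lceil\sqrt m\rceil$. The lengths of all strings are polynomial in $m$. So for large $m$, Lemma \ref{lem:table} supplies for each $j$ a table $\Gamma_j$ whose arguments are a list and a slot value. A pair of actions is in $\Win$ if
\[
V_{j,u}\ne\Gamma_j(A_{j,u},f_{j,u}(z))\qquad\text{for all }(j,u).
\]
Since $t$ is onto and $q\ge2$, every pair of questions has a winning pair of actions.

{\em If $\TM$ halts.} The second player follows a plan whose length $n$ is a large multiple of $K$. There are $Jn$ classes in all. Given a vector $v\in[q]^{Jn}$, the first player acts as follows. For each class, it lists the question strings of the $k$ slots of that class in a fixed order. At each of these slots it outputs this list, the pointer to the slot's own string, and the entry of $v$ for the class.

All slots of a class now impose the same condition. So for every pair of question sequences, the fraction of vectors $v$ that win at all times is
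\[
(1-1/q)^{Jn}=\bigl(1+\tfrac1{2JK}\bigr)^{-Jn}\ge e^{-n/(2K)}.
\]
A random codebook of $2^{n/K}$ vectors contains no winning vector for a given pair with probability at most $\exp(-(2/\sqrt e)^{n/K})$. There are only exponentially many pairs. Thus, for large $n$, one codebook serves all of them, and the advice is an index into it.

{\em If $\TM$ does not halt.} Suppose that $(Y^n,Z^n)$ meets the error condition and violates (\ref{eq:game}). In what follows, $o(1)$ denotes explicit quantities that tend to zero as $m\to\infty$ and do not depend on $n$ or on the distribution.

Let $Y_{(j)}$ consist of all lists, pointers, and tasks of family $j$ in $Y^n$, and let $U_j=(Y_{(1)},\dots,Y_{(j-1)})$. Fix $j$ and order its $nk$ slots. For a slot $\nu$, let $A_\nu$ and $V_\nu$ be its list and task, let $S_\nu$ be the string selected by its pointer, and let $B_\nu$ be its value in $F_j$. Put $U_{j,\nu}=(U_j,(B_{\nu'})_{\nu'<\nu})$. By the chain rule,
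\[
I(Y_{(j)};Z^n|U_j)\ge\sum_\nu I(A_\nu,V_\nu;B_\nu|U_{j,\nu}).
\]
Apply Lemma \ref{lem:table} conditionally on each value of $U_{j,\nu}$, and bound the probabilities of lightness by (\ref{eq:light}). Since $A_\nu$ leaves at most $k$ possibilities for $S_\nu$, and $\kappa=o(m)$,
\[
I(A_\nu,V_\nu;B_\nu|U_{j,\nu})\ge\frac1{4q}\Bigl(\frac{H(S_\nu|U_{j,\nu})}{m^j}+\frac{H(B_\nu|U_{j,\nu})}\lambda-1-o(1)\Bigr)-\Pr(V_\nu=\Gamma_j(A_\nu,B_\nu)).
\]
The earlier families use much shorter strings, so $H(U_j)\le nkJ(km^{j-1}+\log(kq))$. Because (\ref{eq:game}) fails,
\begin{align*}
\sum_\nu H(S_\nu|U_{j,\nu})&\ge H((S_\nu)_\nu|Z^n,U_j)\ge nkm^j-Kn-H(U_j)=nkm^j(1-o(1)),\\
\sum_\nu H(B_\nu|U_{j,\nu})&=H(F_j|U_j)\ge H(F_j)-Kn.
\end{align*}
The error probabilities, over all $j$ and $\nu$, sum to at most $Jk\epsilon n=n$. Soundness and $\Delta(t(Z^n))\le Kn$ give $\Phi(Z^n)\ge(b-1-o(1))n$. Summing over $j$, we obtain
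\[
I(Y^n;Z^n)=\sum_jI(Y_{(j)};Z^n|U_j)\ge\frac J{4q}\bigl(b-1-o(1)\bigr)n-n.
\]
Choose $m$ so that the tables exist and this last $o(1)$ is at most one. Both conditions are explicit, so $m$ can be computed. Since $q\le3JK$,
\[
I(Y^n;Z^n)\ge\Bigl(\frac{b-2}{12K}-1\Bigr)n=(K+1)n,
\]
which contradicts the failure of (\ref{eq:game}).
\end{proof}

\subsection{Main results (Section \ref{sec:results})}

\subsubsection{Broadcast - Theorem \ref{thm:bc}}

Take the game of Theorem \ref{thm:game} with $2K$ in place of $K$, and let $X=(S,T)$ be uniform. Let $\mathcal P$ be the set of distributions $p(y,z|x)$ under which $s(Y)=S$, $t(Z)=T$, and $(Y,Z)\in\Win$ with probability one. It is a nonempty product of simplices, and $I(X;Y,Z)=H(X)$ throughout it.

Choose a rational $0<\tau<1/4$ with $2H_b(2\tau)+2\tau\log(|\mathcal Y||\mathcal Z|)<1/(2K)$, where $H_b$ is the binary entropy function. Output a finite list of rational members of $\mathcal P$ such that every $p^*\in\mathcal P$ has $\|p_0p^*-p_0p\|_{TV}\le\tau$ for some $p$ in the list.

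{\em Achievability.} Suppose $\TM$ halts. Send $S^n$ and a winning advice string to node Y, and send $T^n$ to node Z. The sum rate is $H(X)+1/(2K)$, and the expected joint type is $p_0p^*$ for some $p^*\in\mathcal P$. Let $p$ be a member of the list within $\tau$ of it.

Repeat the code over many blocks. Using a maximal coupling of $p^*(\cdot|x)$ and $p(\cdot|x)$, the encoder modifies the pair of actions at each time, independently. The blocks are i.i.d., so the joint type of the modified sequences converges in probability to $p_0p$. With probability tending to one, at most a fraction $2\tau$ of the times are modified. Sending the modifications to both nodes costs less than $1/(2K)$ bits per letter in total. The encoder's randomness can be fixed, as in \cite[Theorem 2]{cpc}. So $p$ has redundancy at most $1/K$.

{\em Converse.} Suppose $\TM$ does not halt, and let $(R_1,R_2,p)\in\mathcal C_{p_0}$ with $p\in\mathcal P$. There are codes whose rates tend to $(R_1,R_2)$ and whose expected joint types tend to $p_0p$. Along these codes, the average probabilities of $s(Y_i)\ne S_i$, of $t(Z_i)\ne T_i$, and of $(Y_i,Z_i)\notin\Win$ tend to zero. By Fano's inequality, both deficiencies in (\ref{eq:game}) are $o(n)$, and $H(Y^n,Z^n)\ge nH(X)-o(n)$. Hence
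\[
2Kn-o(n)\le I(Y^n;Z^n)\le n(R_1+R_2-H(X))+o(n).
\]

\subsubsection{Multiple descriptions - Theorem \ref{thm:md}}

Take the game and the number $\epsilon$ of Theorem \ref{thm:game}. We build a set of cells, organized into a row for each $y\in\mathcal Y$ and a column for each $z\in\mathcal Z$. For each $(y,z)\notin\Win$, create one cell that belongs to both row $y$ and column $z$. For each $(y,z)\in\Win$, create two cells, one belonging only to row $y$ and one belonging only to column $z$. Every row has $|\mathcal Z|$ cells, and every column has $|\mathcal Y|$ cells. Row $y$ and column $z$ share a cell exactly when $(y,z)\notin\Win$.

Let $W$ assign a string of $N=\lceil(K+1+\log(|\mathcal Y||\mathcal Z|))/\epsilon\rceil$ bits to each cell, and let $X=(S,T,W)$ be uniform. A reconstruction of decoder 1 consists of an action $y$ and a string for each cell of row $y$. It has distortion zero if $s(y)=S$ and all these strings agree with $W$, and distortion one otherwise. Decoder 2 is treated in the same way, with an action $z$, column $z$, and the condition $t(z)=T$.

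{\em Achievability.} Suppose $\TM$ halts. The encoder finds a winning advice string and the resulting actions $Y^n$ and $Z^n$. The first description contains $S^n$, the advice, and the contents of row $Y_i$ at each time $i$. The second contains $T^n$, the contents of column $Z_i$ at each time, and then the contents of all remaining cells. Since every pair $(Y_i,Z_i)$ wins, no cell is sent twice. Both descriptions have fixed length, and the total is $nH(X)+n/K$ bits. Each side decoder computes its actions and reads off its strings. The central decoder knows both action sequences and recovers all of $X^n$.

{\em Converse.} Suppose $\TM$ does not halt, and that some achievable pair has $R=R_1+R_2-H(X)<K$. Let $Y^n$ and $Z^n$ be the actions in the side reconstructions. Fano's inequality for the central decoder gives $H(M_1,M_2)\ge nH(X)-o(n)$, so $I(M_1;M_2)\le nR+o(n)$. Since $Y^n$ is a function of $M_1$ and $Z^n$ is a function of $M_2$,
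\begin{equation}\label{eq:mdinfo}
I(Y^n;Z^n)\le nR+o(n),\qquad I(M_1;M_2|Y^n,Z^n)\le nR+o(n).
\end{equation}

Let $\epsilon_n$ be the average probability that $(Y_i,Z_i)\notin\Win$, and let $O$ be the contents of the shared cells at those times. By (\ref{eq:subset}),
\[
H(O|Y^n,Z^n)\ge nN\epsilon_n-n\log(|\mathcal Y||\mathcal Z|).
\]
Each side decoder reproduces a shared cell whenever its distortion is zero. So $H(O|M_j,Y^n,Z^n)=o(n)$ for $j=1,2$, again by Fano's inequality. Now (\ref{eq:common}) and (\ref{eq:mdinfo}) give $H(O|Y^n,Z^n)\le nR+o(n)$. By the choice of $N$, we have $\epsilon_n\le\epsilon$ for large $n$.

Thus (\ref{eq:game}) applies. Its two deficiencies are $o(n)$, because the side distortions vanish. This gives $I(Y^n;Z^n)\ge Kn-o(n)$, contrary to (\ref{eq:mdinfo}).

\subsubsection{Computable bounds - Corollary \ref{cor:bounds}}

Apply Theorem \ref{thm:bc} or \ref{thm:md} with $3K$ in place of $K$. Let $U^*$ be the value of $U$ on the instance produced, or its minimum over the list. If the first assertion failed, we would have $U^*<K$ when $\TM$ halts and $U^*\ge3K$ otherwise. If the second failed, we would have $U^*\le1/(3K)$ when $\TM$ halts and $U^*>1/K$ otherwise. In either case, evaluating $U^*$ would decide the halting problem.

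\subsubsection{Repeated games - Theorem \ref{thm:rep}}

Take the game of Theorem \ref{thm:game}. If $\TM$ halts, some fixed advice string wins on at least a fraction $2^{-n/K}$ of the pairs of question sequences. Hence $\bar\omega(G)\ge2^{-1/K}$.

If $\TM$ does not halt, consider a strategy for the $n$-fold game that wins with probability $\omega>0$. Let $(S^n,T^n)$ be uniform on the set where it wins. Then $Y^n$ and $S^n$ determine each other, as do $Z^n$ and $T^n$. So (\ref{eq:game}) reads
\[
Kn<I(S^n;T^n)+\Delta(S^n)+\Delta(T^n)=\Delta(S^n,T^n)=\log(1/\omega).
\]
Thus $\omega(G^n)\le2^{-Kn}$ for every $n$.

\section{Remarks}

The good codes in our instances are simple. They permute the time axis, copy and combine strings, and use one covering codebook. What cannot be determined is whether suitable permutations exist at some block length. In particular, no computable function of a two-description instance bounds the block length needed to come within one bit of the optimal sum rate, since otherwise a search over codes would approximate it.

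The network is fixed throughout, but the alphabets are very large and grow with the machine. Our results therefore do not rule out formulas for particular sources. They do not settle whether the golden-ratio rates of \cite{cpc} are optimal for assigning three tasks. They also do not exhibit a single rational instance whose redundancy is an uncomputable real number.

For general finite sources, however, the search for a computable characterization of either region has a negative answer. It remains to find out which restrictions on the source, the distortions, or the desired coordination prevent a code from profiting by rearranging time.

\end{document}
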